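\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fh}{\mathfrak{h}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On the Tate conjecture for certain automorphic motives:
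the case of Siegel threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove the Tate conjecture for arbitrary tensor products of the Grothendieck
motives of elliptic modular forms and of generic Siegel modular forms of genus
two, in all cohomological weights and levels, provided each factor has large
Galois image. The geometric input is an algebraic isomorphism between the
motive of a generic endoscopic form and a Tate twist of Scholl's motive. We
deduce the Tate conjecture, in every codimension and over every number field,
for all products of paramodular threefolds of squarefree level.

\medskip
\noindent Keywords: Siegel threefolds, Tate conjecture, intersection motive,
endoscopy, paramodular varieties.
\end{abstract}

\noindent{\footnotesize Math.\ Subj.\ Class.\ (2020): 14G35 (11F46, 11F70,
11F80, 14C15, 14C25).}

\tableofcontents

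\setcounter{section}{-1}
\section{Introduction}

Scholl attached Grothendieck motives to elliptic eigenforms \cite{Sc}, and
Wildeshaus did so for Siegel eigenforms of genus two \cite{Wi2}. These
constructions provide objects. Our aim is to determine the \emph{morphisms} of
the tensor category they generate. The Tate conjecture predicts that the
morphisms are those of the associated Galois representations.

For the powers of one motive with large Galois image, this is a matter of
invariant theory. The difficulty lies in the fact that one and the same Galois
representation can occur on different varieties. Let $f$ and $g$ be elliptic
newforms of weights $k_1+k_2+4$ and $k_1-k_2+2$, with the same character. Their
generic endoscopic lift to $GSp_4$ contributes a twist of the Galois
representation of $g$ to the cohomology of a Siegel threefold. As $f$ varies,
we obtain infinitely many motives with the same realization up to twist. All of
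them have to be linked by algebraic cycles.

We show that the Gysin morphism of a product of two modular curves supplies
these cycles in every weight. From this we derive the Tate conjecture for the
tensor category generated by the motives with large image coming from elliptic
forms and from globally generic Siegel forms (Theorem~\ref{Main}). We also
obtain the following geometric statement (Theorem~\ref{Para}).

\medskip
\noindent\emph{Let $X$ be any finite product of compactified modular curves
$X_0(N)$ and of toroidally compactified moduli spaces of $(1,N)$-polarized
Abelian surfaces, all levels $N$ being squarefree. Let $\ell\ge5$ be prime to
the levels. Then every $\ell$-adic Tate class on $X$, in any degree and over
any number field, is algebraic.}
\medskip

Let us describe earlier work. The Tate conjecture for divisors on a single
Siegel threefold is due to Weissauer \cite{We1}. The period which we use is the
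residue of Novodvorsky's integral \cite{N}; see also \cite{KRS}. Its
interpretation in terms of a cycle on the product of a Siegel threefold and a
modular curve is due to Lemma \cite{Le}, for constant coefficients. Sweeting
\cite{Sw} showed, over totally real fields, that this cycle accounts for the
Tate classes of exactly the generic members of the endoscopic packets. To our
knowledge, the weights considered in these two papers satisfy $k_2=0$, and
hence are not among the regular weights of \cite{Wi2}. The cycle used below is
theirs, with more general coefficients. The archimedean zeta integrals were
computed by Moriyama \cite{Mor}. To see that the \emph{cohomological} vector is
a test vector, we give instead a short algebraic argument, valid in all
weights. Finally, Faber and van der Geer \cite{FG} conjectured a formula for
the endoscopic part of the motive in level one. It is known for the
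realizations \cite{We3,Pe}. For regular weights, we prove it for Grothendieck
motives.

Two limitations should be stated at the outset. First, we work modulo
homological equivalence. The question raised in the last section of \cite{Wi2},
whether Hecke idempotents lift to Chow motives, is not settled here; we only
obtain the special case of a Chow lift given in Corollary~\ref{CorChow}.
Second, there are Tate classes on products of Kuga--Sato varieties which our
method does not reach. They are discussed in Remark~\ref{Left}.

The article is organized as follows. Section~\ref{S1} recalls the motives,
states Theorem~\ref{Main}, and draws its first consequences. The theorem is
proved in Section~\ref{S2}. Weight structures allow us to pass from cycles on
open Shimura varieties to morphisms of intersection motives. The main point is
then the non-vanishing of the Gysin morphism (Theorem~\ref{Gysin}).
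Section~\ref{S3} treats paramodular threefolds. There, the hypothesis on the
Galois images can be proved, and the Saito--Kurokawa lifts can be included.

\medskip
\noindent{\bf Conventions}: We fix embeddings of $\Qb$ into $\C$ and into
$\Qb_\ell$. For $k\subset\Qb$, we write $\Mot(k)$ for the category of pure
motives over $k$ modulo homological equivalence, with coefficients in $\Qb$.
Its Hom spaces are finite dimensional, so the Krull--Schmidt theorem holds. The
$\Qb_\ell$-linear realization of $X$ is denoted by $X_\ell$, and the Lefschetz
motive by $\LL$. We regard Chow motives as the objects of weight zero for the
weight structure on geometrical motives \cite{Bon}. We shall use that weights
add under tensor products, and that there are no non-zero morphisms from
weights $\le0$ to weights $\ge1$.

\section{Statement of the main result}\label{S1}

Let $G=GSp_{4,\Q}$, with similitude character $\lambda$. For a neat open
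compact subgroup $K\subset G(\A_f)$, let $\tilde a:M^K\to\mathrm{Spec}\,\Q$ be
the Siegel threefold of level $K$. Let $V$ be an irreducible algebraic
representation of $G$, whose restriction to $Sp_4$ has highest weight
$(k_1,k_2)$, $k_1\ge k_2\ge0$. Put
\[
d:=k_1-k_2\;.
\]
Ancona \cite{An} attaches to $V$ a relative Chow motive $\CV$ over $M^K$,
compatibly with tensor products. Write
\[
C(V):=\tilde a_*\CV\;,\qquad C_c(V):=\tilde a_!\CV\;.
\]
These motives realize to $H^*(M^K,V)$ and $H_c^*(M^K,V)$, up to a shift of
degrees by the weight of $V$.

\begin{Thm}[Wildeshaus]\label{Int}
The natural morphism $C_c(V)\to C(V)$ factors through a Chow motive $I(V)$ over
$\Q$, with the following properties.
\begin{enumerate}
\item[(a)] The fibre of $C_c(V)\to I(V)$ has weights $\le-1$, and the cone of
$I(V)\to C(V)$ has weights $\ge1$.
\item[(b)] The factorization realizes to the one through intersection
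cohomology of the Baily--Borel compactification.
\item[(c)] Every Hecke operator on intersection cohomology is induced by an
endomorphism of $I(V)$.
\end{enumerate}
\end{Thm}

For regular weights, this is contained in \cite[Sect.~1]{Wi2}. The general case
is contained in the main results of \cite{Wi1}. The same holds for modular
curves and irreducible representations of $GL_2$ \cite{Sc,Wi1}, and we use the
same notation for them.

The Hecke algebra thus acts on the image of $I(V)$ in $\Mot(\Q)$. It acts
through a semi-simple quotient, since intersection cohomology equals
$L^2$-cohomology. For an irreducible representation $\pi_f$ of $G(\A_f)$ with
$\pi_f^K\ne0$, let $\CI(\pi_f)$ be the $\pi_f^K$-isotypic direct factor. A
primitive idempotent cuts out a motive $\CW(\pi_f)$ such that
\[
\CI(\pi_f)\cong\CW(\pi_f)^{\oplus\dim\pi_f^K}\;.
\]
This is the motive of \cite{Wi2}. For a cuspidal representation $\sigma$ of
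$GL_2(\A)$ contributing to the cohomology of modular curves, the analogous
motive is denoted by $\CM(\sigma_f)$. It has rank two, and is a Tate twist of a
motive of Scholl. The Galois representation $\CM(\sigma_f)_\ell$ is
irreducible. If $\sigma$ is not of CM type, then the Zariski closure of its
image contains $SL_2$ \cite{R}.

\begin{Def}
A cuspidal automorphic representation $\pi=\pi_\infty\otimes\pi_f$ of $G(\A)$
is \emph{generic of weight $V$} if it is globally generic, and if $\pi_\infty$
is the generic discrete series representation having relative Lie algebra
cohomology with coefficients in $V$.
\end{Def}

We collect what we need to know about these representations.

\begin{Thm}\label{Known}
Let $\pi$ be generic of weight $V$, with central character $\omega_\pi$.
\begin{enumerate}
\item[(a)] {\rm(\cite{AS})} The representation $\pi$ has a transfer
$\Pi\cong\Pi^\vee\otimes\omega_\pi$ to $GL_4$. Either $\Pi$ is cuspidal, or
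$\Pi=\sigma'\boxplus\sigma$, for cuspidal representations $\sigma'$ and
$\sigma$ of $GL_2(\A)$ with central character $\omega_\pi$, whose archimedean
components are discrete series of weights $k_1+k_2+4$ and $d+2$, respectively.
\item[(b)] {\rm(\cite{So2,JiS})} Among globally generic cuspidal
representations, $\pi$ is determined by almost all of its local components.
\item[(c)] {\rm(\cite{Ar,GT,We2,We3})} The representation $\pi_f$ occurs in
intersection cohomology in degree three only. If $\Pi$ is cuspidal, then
$\CW(\pi_f)$ has rank four, and the semi-simplification of $\CW(\pi_f)_\ell$ is
the Galois representation attached to $\Pi$. Otherwise, $\CW(\pi_f)$ has rank
two.
\end{enumerate}
\end{Thm}

We call $\pi$ \emph{stable} if $\Pi$ is cuspidal. Otherwise we call $\pi$
\emph{endoscopic}, and refer to $\sigma$ as its \emph{lower constituent}. The
normalization of the Galois representation in (c) will be immaterial.

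\begin{Def}
A Galois representation on a $\Qb_\ell$-vector space $W$ is \emph{large} if the
Zariski closure of its image lies between $Sp(W)$ and $GSp(W)$, for some
symplectic form on $W$.
\end{Def}

\begin{Rem}
If $\pi$ is stable, then $\pi_f$ is also the finite part of a holomorphic
cuspidal representation. If moreover $\pi$ is neither an automorphic induction
nor a symmetric cube lift, then $\CW(\pi_f)_\ell$ is large for almost all
$\ell$ \cite{Ws}.
\end{Rem}

Let $\CT\subset\Mot(\Q)$ be the full subcategory generated, under direct sums,
direct factors, tensor products and duals, by $\LL$ and by the following
motives, of all weights and levels:
\begin{enumerate}
\item[(1)] $\CM(\sigma_f)$, for $\sigma$ not of CM type,
\item[(2)] $\CW(\pi_f)$, for $\pi$ generic and endoscopic, with lower
constituent not of CM type,
\item[(3)] $\CW(\pi_f)$, for $\pi$ generic and stable, with $\CW(\pi_f)_\ell$
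large.
\end{enumerate}

\begin{Thm}\label{Main}
{\rm(a)} Let $\pi$ be generic of weight $V$ and endoscopic, with lower
constituent $\sigma$. Then there is an isomorphism
\[
\CM(\sigma_f)\otimes\LL\;\cong\;\CW(\pi_f)
\]
in $\Mot(\Q)$.

\noindent{\rm(b)} For all $X,Y\in\CT$ and every number field $k$, the map
\[
\Hom_{\Mot(k)}(X,Y)\otimes_{\Qb}\Qb_\ell\longrightarrow
\Hom_{\Gal(\Qb/k)}(X_\ell,Y_\ell)
\]
is bijective.
\end{Thm}

Part~(a) allows $\sigma$ to be of CM type. The proof occupies
Section~\ref{S2}. We first list some consequences.

\begin{Cor}
The category $\CT$ is semi-simple Abelian. Homological and numerical
equivalence agree on it, over every number field.
\end{Cor}

\begin{proof}
The realizations of the generators are irreducible. Hence the realizations of
all objects are semi-simple, and remain so on open subgroups. By
Theorem~\ref{Main}~(b), all endomorphism algebras in $\CT$ are semi-simple.
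This gives the first claim. The second follows because the pairing between the
invariants of a semi-simple representation and those of its dual is perfect.
\end{proof}

Let $S[w]$ be Scholl's motive, with rational coefficients, of the space of cusp
forms of weight $w$ for $SL_2(\mathbb Z)$. Let $s_w$ be the dimension of that
space.

\begin{Cor}
Assume that $k_1>k_2>0$, that $k_1+k_2$ is even, and that $V$ is of weight
$k_1+k_2$. Then the intersection motive of level $G(\widehat{\mathbb Z})$,
viewed as a Grothendieck motive with rational coefficients, is isomorphic to
\[
S[d,k_2+3]\;\oplus\;
\bigl(S[d+2]\otimes\LL^{k_2+1}\bigr)^{\oplus s_{k_1+k_2+4}}\;.
\]
Here $S[d,k_2+3]$ is the direct factor belonging to the stable representations.
\end{Cor}

\begin{proof}
In regular weight, only stable and endoscopic representations contribute. The
endoscopic ones of level one are generic, and there is exactly one for each
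pair of normalized eigenforms of weights $k_1+k_2+4$ and $d+2$ \cite{Pe}. A
rational Hecke idempotent separates the two types. Theorem~\ref{Main}~(a) gives
the isomorphism with coefficients in $\Qb$. The isomorphisms form a Zariski
open subset of a finite dimensional Hom space defined over $\Q$. Therefore,
there is one with rational coefficients.
\end{proof}

\begin{Cor}\label{CorChow}
Let $\pi$ be generic and endoscopic, and assume $k_1=k_2$. Then $\CW(\pi_f)$
lifts to a direct factor of the Chow motive $I(V)$, which is finite dimensional
in the sense of Kimura.
\end{Cor}

\begin{proof}
Here $\sigma$ has weight two. Thus $\CM(\sigma_f)\otimes\LL$ lifts to a Tate
twist $P$ of a direct factor of $h^1$ of a curve. Lift the isomorphism of
Theorem~\ref{Main}~(a) and its inverse to morphisms $P\to I(V)\to P$. Their
composite is the identity, because endomorphisms of $h^1$ of a curve are
determined by their action on cohomology.
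\end{proof}

\section{Proof of the main result}\label{S2}

We begin with formal properties of the motives. In the next three statements,
$\pi$ is generic of weight $V$. The statements and their proofs apply equally
to cuspidal representations of $GL_2$, and to mixed pairs.

\begin{Lem}\label{NonEis}
The generalized eigenspaces of the unramified Hecke algebra attached to $\pi$
in $H^*_c(M^K,V)$, in intersection cohomology and in $H^*(M^K,V)$ are
identified by the natural maps. They consist of cuspidal classes.
\end{Lem}

\begin{proof}
Both $H^*(M^K,V)$ and $L^2$-cohomology are the direct sum of cuspidal
cohomology and of a part whose eigenvalues are those of representations induced
from cuspidal representations of proper Levi subgroups \cite{FS}. The transfer
of such an induced representation to $GL_4$ is an isobaric sum which either
contains a character, or has the form $\tau\boxplus(\tau\otimes\chi)$. By
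Theorem~\ref{Known}~(a) and \cite{JS}, it differs from $\Pi$; note that
$\sigma'$ and $\sigma$ have different weights. This proves the claim for the
last two spaces. Cuspidal classes lift to $H^*_c$. Poincar\'e duality and the
claim for $\pi^\vee$ show that the dimensions agree.
\end{proof}

In particular, $H^*(M^K,V)$ has a canonical $\pi_f$-isotypic direct factor,
equal to the realization of $\CI(\pi_f)$.

\begin{Lem}\label{Transport}
Let $k=\Q$ or $k=\Qb$.

\noindent{\rm(a)} Let $\pi'$ be generic of weight $V'$, and let
$\phi:C(V)\otimes\LL^n\to C(V')$ be a morphism over $k$. (The two levels may
differ.) Then the block of the realization of $\phi$ going from the
$\pi_f$-part to the $\pi'_f$-part is induced by a morphism
$\CI(\pi_f)\otimes\LL^n\to\CI(\pi'_f)$ in $\Mot(k)$.

\noindent{\rm(b)} If morphisms $X\to Y$ and $Y\to X$ in $\Mot(k)$ both have
bijective realizations, then both are isomorphisms.
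\end{Lem}

\begin{proof}
(a): The composite $I(V)\otimes\LL^n\to C(V')$ has its source in weight zero.
By Theorem~\ref{Int}~(a), it lifts to $I(V')$. Compose the lift with the
isotypic projectors, and apply Lemma~\ref{NonEis}.

(b): The characteristic polynomial of either composite on the Betti realization
has coefficients in $\Qb$, and a non-zero constant term. By the
Cayley--Hamilton theorem, the composite is invertible.
\end{proof}

\begin{Prop}\label{Formal}
{\rm(a)} Up to isomorphism, $\CW(\pi_f)$ does not depend on $K$.

\noindent{\rm(b)} We have $\CW(\pi_f)^\vee\cong\CW(\pi_f^\vee)\otimes\LL^{-3}$.
Likewise, $\CM(\sigma_f)^\vee\cong\CM(\sigma_f^\vee)\otimes\LL^{-1}$.

\noindent{\rm(c)} Let $\chi$ be the product of a Dirichlet character and of an
integral power of the norm. Over $\Qb$, the motive of $\pi\otimes\chi$ is
isomorphic to a Tate twist of $\CW(\pi_f)$.

\noindent{\rm(d)} Over $\Qb$, the dual of $\CW(\pi_f)$ is isomorphic to a Tate
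twist of $\CW(\pi_f)$.
\end{Prop}

\begin{proof}
(a): Apply Lemma~\ref{Transport} to the pull-back and the trace along
$M^{K'}\to M^K$, for $K'\subset K$. Note that an idempotent of rank one on
$\pi_f^K$ also defines one of rank one on $\pi_f^{K'}$.

(b): Poincar\'e duality provides morphisms
\[
\LL^3\longrightarrow C(V)\otimes C(V^\vee)\;,\qquad
C_c(V)\otimes C_c(V^\vee)\longrightarrow\LL^3\;.
\]
By Theorem~\ref{Int}~(a), the first lifts to $I(V)\otimes I(V^\vee)$, and the
second extends to it. By Lemma~\ref{NonEis}, their components on
$\CI(\pi_f)\otimes\CI(\pi_f^\vee)$ realize to a perfect copairing and a perfect
pairing. Lemma~\ref{Transport}~(b) gives
$\CI(\pi_f)^\vee\cong\CI(\pi_f^\vee)\otimes\LL^{-3}$. Conclude by the
Krull--Schmidt theorem.

(c): A twist by a power of the norm amounts to a twist of $V$ by a power of
$\lambda$, hence to a Tate twist. If $\chi$ has finite order and $K$ is small,
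then $\chi\circ\lambda$ is a locally constant function on $M^K_{\Qb}$, with
values in $\Qb^*$. Multiplication by it is an automorphism of $C(V)$ over
$\Qb$. It carries the part belonging to $\pi$ onto the part belonging to
$\pi\otimes\chi$. Apply Lemma~\ref{Transport} to this automorphism and to its
inverse, and use the Krull--Schmidt theorem.

(d): This follows from (b) and (c), since
$\pi^\vee\cong\pi\otimes\omega_\pi^{-1}$.
\end{proof}

Next, we define the cycle. Write the standard representation $V_{1,0}$ of $G$
as the orthogonal sum $E_1\oplus E_2$ of two symplectic planes. The subgroup
preserving both is
\[
H=GL_2\times_{\mathbb G_m}GL_2\subset G\;.
\]
Let $p:H\to GL_2$ be the first projection. Its kernel is the second factor
$SL_2$.

Up to a power of $\lambda$, the representation $V$ is the Cartan product of $d$
copies of $V_{1,0}$ and $k_2$ copies of the five-dimensional representation
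$V_{1,1}\subset\Lambda^2V_{1,0}$. The latter contains a non-zero vector $w$
fixed by $SL_2\times SL_2$. Cartan products of non-zero vectors are non-zero.
Therefore,
\[
U:=\Sym^d(E_1)\cdot w^{k_2}\subset V
\]
is a subrepresentation of $H$ of dimension $d+1$. It is the pull-back under $p$
of an irreducible representation of $GL_2$, again denoted by $U$. If $\pi$ is
generic of weight $V$ and endoscopic, then its lower constituent $\sigma$
contributes to cohomology with coefficients in $U$, as one sees by comparing
weights and central characters.

Take $K$ to be a principal congruence subgroup of sufficiently divisible level.
Let $M_H$ and $Y$ be the Shimura varieties of $H$ and $GL_2$ of the same
principal level. There are morphisms
\[
Y\stackrel{p}{\longleftarrow}M_H\stackrel{\iota}{\longrightarrow}M^K\;,
\]
where $\iota$ is finite, of codimension one. Ancona's functor is compatible
with these pull-backs \cite{T}. Composing $p^*$, the inclusion $U\subset V$ and
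the Gysin morphism of $\iota$, we get a morphism
\[
\gamma:C(U)\otimes\LL\longrightarrow C(V)
\]
of motives over $\Q$.

\begin{Thm}\label{Gysin}
Let $\pi$ be generic of weight $V$ and endoscopic, with lower constituent
$\sigma$. If $K$ is small enough, then the block of the realization of $\gamma$
going from the $\sigma_f$-part to the $\pi_f$-part is non-zero.
\end{Thm}

The proof will be given after Lemma~\ref{Branch}. Its global input is the
following known result.

\begin{Thm}[\cite{N,So1,Mor}]\label{Period}
Let $\pi'$ be a globally generic cuspidal representation of $G(\A)$, and $\tau$
a cuspidal representation of $GL_2(\A)$. Assume that both are discrete series
at infinity, and that the product of their central characters is trivial. If
the partial $L$-function $L^S(s,\pi'\times\tau)$ of degree eight has a pole at
$s=1$, then
\[
P(F,\varphi):=\int_{Z(\A)H(\Q)\backslash H(\A)}F(h)\,\varphi(p(h))\,dh
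\]
is not identically zero on $\pi'\otimes\tau$. Here $Z$ is the center of $G$.
\end{Thm}

Let us recall the reason. If one inserts a mirabolic Eisenstein series on the
second factor $GL_2$, then the integral unfolds to the product of
$L^S(s,\pi'\times\tau)$ and of finitely many local integrals, which can be
chosen not to vanish at $s=1$. The residue of the Eisenstein series at $s=1$ is
a constant function.

Theorem~\ref{Period} does not specify the archimedean vectors. To control them,
let $K_\infty\cong U(2)$ be a maximal compact subgroup of $Sp_4(\R)$ containing
the torus $T=SO(2)\times SO(2)$ of $SL_2(\R)\times SL_2(\R)$. From now on,
weights are taken with respect to $T$. In the complexified Cartan decomposition
$\mathfrak{sp}_4=\mathfrak k\oplus\Fp$, we have $\Fp=\Fp^+\oplus\Fp^-$, with
root vectors
\[
\Fp^+=\langle X_{2,0},X_{1,1},X_{0,2}\rangle\;,\qquad
\Fp^-=\langle X_{0,-2},X_{-1,-1},X_{-2,0}\rangle\;.
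\]
The vectors $X_{\pm2,0}$ belong to the first factor $SL_2$, and the vectors
$X_{0,\pm2}$ to the second.

For $m\ge n$, the irreducible representation $\tau_{m,n}$ of $K_\infty$ is the
space of binary forms of degree $m-n$ in $x,y$, twisted by $\det^n$. The
monomial $x^py^q$ has weight $(p+n,q+n)$. The Cartan product
$\tau_{m,n}\otimes\tau_{m',n'}\to\tau_{m+m',n+n'}$ is multiplication of forms.
We have $\Fp^+=\tau_{2,0}$ and $\Fp^-=\tau_{0,-2}$. In both cases, the root
vectors, in the order listed above, correspond to non-zero multiples of $x^2$,
$xy$ and $y^2$.

Put $a:=k_1+3$ and $b:=k_2+1$, so that $a-b=d+2$. For the representations $V$
and $V^\vee$ alike, the Harish-Chandra module of the generic discrete series
restricts to $Sp_4(\R)$ as $D^+\oplus D^-$. Here $D^+$ has Harish-Chandra
parameter $(k_1+2,-k_2-1)$, and $D^-$ is its dual. The positive roots for $D^+$
are
\begin{equation}\label{roots}
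(1,-1)\;,\quad(2,0)\;,\quad(1,1)\;,\quad(0,-2)\;.
\end{equation}
Its minimal $K_\infty$-type is $\tau^+:=\tau_{a,-b}$. The highest weight of any
of its $K_\infty$-types is obtained from $(a,-b)$ by adding positive roots
\cite[II.5]{BW}. In particular, its first coordinate is at least $a$. Now
\[
\Fp^-\otimes\tau^+=\tau_{a,-b-2}\oplus\tau_{a-1,-b-1}\oplus\tau_{a-2,-b}\;,
\]
and the last two summands do not occur in $D^+$. We obtain the first of the
following statements, which are instances of Schmid's equations. The second,
for the minimal type $\tau^-:=\tau_{b,-a}$ of $D^-$, is its complex conjugate.
\begin{enumerate}
\item[$(+)$] The action $\Fp^-\otimes\tau^+\to D^+$ factors through the Cartan
product.
\item[$(-)$] The action $\Fp^+\otimes\tau^-\to D^-$ factors through the Cartan
product.
\end{enumerate}
Let $v_0:=x^ay^b\in\tau^+$. It spans the space of weight $(d+2,0)$ in $\tau^+$.

\begin{Prop}\label{Test}
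Let $\mu$ be a non-zero linear form on $D:=D^+\oplus D^-$. Assume that $\mu$
vanishes on all weight spaces other than that of weight $(d+2,0)$, and on
\[
X_{2,0}D+X_{0,2}D+X_{0,-2}D\;.
\]
Then $\mu(v_0)\ne0$.
\end{Prop}

\begin{proof}
Suppose that $\mu(v_0)=0$. Then $\mu$ vanishes on $\tau^+$. It also vanishes on
$\tau^-$, all of whose weights have coordinate sum $-(d+2)$.

Let $D_n^\pm$ be the span of the vectors obtained from $\tau^\pm$ by applying
at most $n$ elements of $\Fp$. These subspaces are $\mathfrak k$-stable and
exhaust $D^\pm$. The space $D_n^\pm/D_{n-1}^\pm$ is a quotient of
$\Sym^n\Fp\otimes\tau^\pm$. We show by induction on $n$ that $\mu$ vanishes on
$D_n^\pm$, which will contradict $\mu\neq0$.

Let $n\ge1$. Consider a monomial $m$ of degree $n$ in the six root vectors, and
a monomial $v\in\tau^\pm$, such that $mv$ has weight $(d+2,0)$. By induction,
$\mu(mv)$ does not depend on the order of the factors of $m$. It is therefore
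zero if $m$ contains one of $X_{2,0}$, $X_{0,2}$, $X_{0,-2}$. We are left with
\[
m=X_{1,1}^h\,X_{-1,-1}^i\,X_{-2,0}^j\;.
\]

First let $v=x^py^q\in\tau^+$. Comparison of the coordinate sums of the weights
gives $h=i+j$. Hence $i+j\ge1$. Comparison of the first coordinates then gives
$p=a+j\ge2$. Choose a factor $X\in\{X_{-1,-1},X_{-2,0}\}$ of $m$, and let it
act first. The Cartan product of $X$ and $v$ is divisible by $x^2$. By $(+)$,
we have $Xv\in X_{0,-2}\tau^+$. So $mv$ can be rewritten with a monomial of
degree $n$ containing $X_{0,-2}$, and $\mu(mv)=0$.

Now let $v\in\tau^-$. This time, $h=i+j+d+2\ge1$. Since $v$ has positive
degree, the monomial $xy\cdot v$ is divisible by $x^2$ or by $y^2$. By $(-)$,
we have $X_{1,1}v\in X_{2,0}\tau^-+X_{0,2}\tau^-$. Again, $\mu(mv)=0$.
\end{proof}

It remains to see that $v_0$ is the vector which the cycle selects. Let
$e\in E_1\otimes\C$ be a non-zero vector of weight $(1,0)$, and put
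$u:=e^d\cdot w^{k_2}\in U\otimes\C$. It has weight $(d,0)$.

\begin{Lem}\label{Branch}
There is a $K_\infty$-equivariant map $\omega:\Lambda^3\Fp\otimes V_\C\to\tau^+$
such that
\[
\omega\bigl((X_{2,0}\wedge X_{0,2}\wedge X_{0,-2})\otimes u\bigr)=v_0\;.
\]
\end{Lem}

\begin{proof}
For the positive system \eqref{roots}, the highest weight of $V_\C$ is
$(k_1,-k_2)$. Let $\xi\in V_\C^\vee$ be a lowest weight vector. Identify
$v\in V_\C$ with the function $g\mapsto\langle v,g\xi\rangle$ on $Sp_4(\C)$.
Cartan products then become products of functions. The vector $\xi$ generates
an irreducible representation of $K_\infty$. Hence restriction of functions to
the complexification $GL_2(\C)$ of $K_\infty$ is an equivariant projection
\[
q:V_\C\longrightarrow\tau_{k_1,-k_2}\;.
\]
For $V_{1,0}=\tau_{1,0}\oplus\tau_{0,-1}$, we have $q(e)\ne0$. For
$V_{1,1}=\tau_{1,1}\oplus\tau_{1,-1}\oplus\tau_{-1,-1}$, we have $q(w)\ne0$,
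because $w$ has weight zero. As $GL_2(\C)$ is an irreducible variety, it
follows that $q(u)=q(e)^dq(w)^{k_2}\ne0$.

Project $\Lambda^3\Fp$ onto
$\Lambda^2\Fp^+\otimes\Fp^-=\tau_{3,1}\otimes\tau_{0,-2}$, apply $q$ to $V_\C$,
and take the Cartan product
\[
\tau_{3,1}\otimes\tau_{0,-2}\otimes\tau_{k_1,-k_2}\longrightarrow
\tau_{k_1+3,-k_2-1}=\tau^+\;.
\]
The vector in the statement is sent to a product of three non-zero binary
forms. This product has weight $(d+2,0)$, and so is a non-zero multiple of
$v_0$. Rescale.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Gysin}]
We have
\[
L^S(s,\pi^\vee\times\sigma)=
L^S(s,\sigma'^\vee\times\sigma)\cdot L^S(s,\sigma^\vee\times\sigma)\;.
\]
At $s=1$, the first factor is non-zero \cite{Sh}, and the second has a pole
\cite{JS}. By Theorem~\ref{Period}, the period $P$ is non-zero on
$\pi^\vee\otimes\sigma$. Fix vectors in $\pi_f^\vee$ and $\sigma_f$ for which
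the resulting invariant form on $\pi_\infty^\vee\otimes\sigma_\infty$ is
non-zero. Take the level so large that both vectors are fixed. We use them to
regard archimedean vectors as automorphic forms.

The restriction of $\sigma_\infty$ to $SL_2(\R)$ is the sum of a lowest weight
module and a highest weight module. The two are exchanged by an element of
$H(\R)$ of similitude $-1$, under which $P$ is invariant. Hence $P$ is non-zero
on the highest weight module. The latter is generated by a vector $\varphi_0$
of weight $-(d+2)$, which is killed by $X_{2,0}$. By invariance, the linear
form $\mu:=P(\,\cdot\,,\varphi_0)$ on $D^+\oplus D^-$ is non-zero. Invariance
also shows that $\mu$ satisfies the hypotheses of Proposition~\ref{Test}, since
the second factor $SL_2$ acts trivially on $\varphi_0\circ p$. We conclude that
\begin{equation}\label{nonzero}
P(v_0,\varphi_0)\ne0\;.
\end{equation}

The differentials of the relative Lie algebra complex of $D^+\otimes V^\vee_\C$
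vanish \cite[II.3]{BW}. So the map $\omega$ of Lemma~\ref{Branch} defines a
closed cuspidal $3$-form on $M^K(\C)$, with values in $V^\vee$. This form is
rapidly decreasing. It thus defines a class $[\omega]$ in the $\pi_f^\vee$-part
of $H^3_c(M^K,V^\vee_\C)$, whose pairing with classes of forms of moderate
growth is given by integration \cite{Bor}.

Let $u^*\in U_\C^\vee$ be the vector of weight $-d$ with
$\langle u,u^*\rangle=1$. In the tensor product of
$\langle X_{2,0},X_{-2,0}\rangle$ and $U_\C^\vee$, send $X_{-2,0}\otimes u^*$
to $\varphi_0$, and all other weight spaces to zero. This defines a closed
cuspidal $1$-form $\eta$ on $Y(\C)$ with values in $U$. Its class lies in the
$\sigma_f$-part.

Evaluate the scalar $4$-form $p^*\eta\wedge\iota^*\omega$ on
$X_{-2,0}\wedge X_{2,0}\wedge X_{0,2}\wedge X_{0,-2}$. By the definition of
$\eta$ and by Lemma~\ref{Branch}, the result is the function
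$h\mapsto\varphi_0(p(h))\,v_0(h)$ on $H(\A)$. Therefore,
\[
\bigl\langle\gamma[\eta],[\omega]\bigr\rangle
=\int_{M_H(\C)}p^*\eta\wedge\iota^*\omega
=c\cdot P(v_0,\varphi_0)\;,
\]
where $c\ne0$ depends only on normalizations. By \eqref{nonzero}, the class
$\gamma[\eta]$ has a non-zero component in the $\pi_f$-part.
\end{proof}

The last ingredient is the standard combination of Goursat's lemma and
invariant theory, familiar from Ribet's work on Abelian varieties. We state it
in the form which is also needed in Section~\ref{S3}.

\begin{Prop}\label{Crit}
Let $X_1,\dots,X_s\in\Mot(\Q)$ have rank two or four. Assume the following.
\begin{enumerate}
\item[(i)] Each $X_{i,\ell}$ is large.
\item[(ii)] Over $\Qb$, each $X_i^\vee$ is isomorphic to a Tate twist of
$X_i$.
\item[(iii)] If $X_{i,\ell}$ is a twist of $X_{j,\ell}$ by a character of
$\Gal(\Qb/\Q)$, then over $\Qb$, the motive $X_i$ is isomorphic to a Tate twist
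of $X_j$.
\end{enumerate}
Then the conclusion of Theorem~\ref{Main}~(b) holds for the category generated
by the $X_i$ and $\LL$.
\end{Prop}

\begin{proof}
Injectivity follows from comparison with Betti cohomology. For surjectivity, it
suffices to prove the following for every object $X$: a class in $X_\ell$ which
is fixed by an open subgroup is a $\Qb_\ell$-linear combination of classes of
cycles over $\Qb$. Indeed, we can apply this to $X^\vee\otimes Y$, and then
average the cycles over a finite Galois group.

By (ii) and (iii), we may assume that no two of the $W_i:=X_{i,\ell}$ are
twists of each other, and that $X$ is a Tate twist of
$\bigotimes_iX_i^{\otimes n_i}$.

The Zariski closure of the Galois image in $\prod_iGSp(W_i)$ is reductive. Let
$\Fh$ be its derived Lie algebra. By (i), it surjects onto each of the simple
algebras $\mathfrak{sp}(W_i)$. Suppose that two of these projections, with
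indices $i\ne j$, have the same kernel. We get a Galois equivariant isomorphism
$\mathfrak{sp}(W_i)\cong\mathfrak{sp}(W_j)$. As $\mathfrak{sp}_2$ and
$\mathfrak{sp}_4$ have no outer automorphisms, it is induced by a linear
isomorphism $W_i\to W_j$. The latter is Galois equivariant up to a character,
contrary to our assumption. So the kernels are distinct, and
$\Fh=\prod_i\mathfrak{sp}(W_i)$.

A class fixed by an open subgroup is therefore fixed by $\prod_iSp(W_i)$. By
the first fundamental theorem of invariant theory, it is a linear combination
of products of the symplectic tensors in the $W_i\otimes W_i$, with permuted
factors. By (ii), a Tate twist of $W_i\otimes W_i$ contains a non-zero
algebraic class. This class is fixed by $Sp(W_i)$, and hence is a multiple of
the symplectic tensor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
(a): Theorem~\ref{Gysin} and Lemma~\ref{Transport}~(a) give a non-zero morphism
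\[
\CM(\sigma_f)\otimes\LL\longrightarrow\CW(\pi_f)
\]
in $\Mot(\Q)$. Its realization is bijective, since both sides have rank two,
and the source is irreducible. The same applies to $\pi^\vee$, whose lower
constituent is $\sigma^\vee$. Dualizing, and using
Proposition~\ref{Formal}~(b), we get a morphism
$\CW(\pi_f)\to\CM(\sigma_f)\otimes\LL$ with bijective realization. Now apply
Lemma~\ref{Transport}~(b).

(b): By (a), the generators of type (2) can be omitted. We apply
Proposition~\ref{Crit} to a finite set of generators of types (1) and (3).
Condition (i) holds by definition and by \cite{R}. Condition (ii) is
Proposition~\ref{Formal}~(d).

Suppose that two realizations differ by a character. This character occurs in a
de~Rham representation. It is thus a power of the cyclotomic character times a
character of finite order. In rank two, strong multiplicity one shows that the
two cuspidal representations differ by a character $\chi$ as in
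Proposition~\ref{Formal}~(c).

In rank four, we find in the same way that the transfers satisfy
$\Pi\cong\Pi'\otimes\chi$. It follows that
\[
\Pi^\vee\otimes\omega_\pi\cong\Pi\cong\Pi^\vee\otimes\omega_{\pi'}\chi^2\;.
\]
A large representation has no non-trivial self-twist, so
$\omega_\pi=\omega_{\pi'}\chi^2$. A semi-simple conjugacy class in $GSp_4(\C)$
is determined by its eigenvalues and its similitude. Hence $\pi$ and
$\pi'\otimes\chi$ agree at almost all places. By Theorem~\ref{Known}~(b), they
are isomorphic.

In both cases, Proposition~\ref{Formal}~(a) and (c) give condition (iii).
\end{proof}

\begin{Rem}\label{Left}
The Tate conjecture predicts further isomorphisms. They should link the motives
of non-generic members of a packet to generic or elliptic ones, and the motive
of a Saito--Kurokawa lift to that of the elliptic form which is lifted. Others
are attached to symmetric cube lifts, to automorphic inductions and to forms of
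CM type. We do not construct any of these. For non-generic endoscopic
representations, it is shown in \cite{Sw} that the cycle considered here does
not suffice.
\end{Rem}

\section{Products of paramodular threefolds}\label{S3}

Let $N$ be squarefree, and let $M_N$ be the Siegel threefold of paramodular
level $N$. It is the coarse moduli space of Abelian surfaces with a
polarization of type $(1,N)$. Choose a neat normal subgroup of finite index in
the level group, and a smooth projective toroidal compactification on which the
quotient group acts. Let $\overline M_N$ be the quotient. It has finite
quotient singularities. Its motive, its cohomology and its rational Chow groups
are the invariants of those of the smooth cover.

\begin{Thm}\label{Para}
Let $X$ be a finite product of threefolds $\overline M_{N_i}$ and of curves
$X_0(N'_j)$, where all levels are squarefree. Let $\ell\ge5$ be a prime
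dividing none of the levels. Then for every number field $k$ and every $n$, the
space
\[
H^{2n}\bigl(X_{\Qb},\Q_\ell(n)\bigr)^{\Gal(\Qb/k)}
\]
is spanned by classes of algebraic cycles on $X_k$.
\end{Thm}

The factors may be repeated, and their number is arbitrary. The proof will be
given after Proposition~\ref{Large}.

We use the classification of the discrete automorphic representations with
paramodular vectors \cite{RS,Sch1,Sch2}, which rests on \cite{Ar,GT}. Those
which contribute to the intersection cohomology of $M_N$ have trivial central
character, and are of the following types.
\begin{enumerate}
\item[(G)] The finite part $\pi_f$ is that of a generic stable representation.
Its conductor divides $N$. It contributes in degree three only.
\item[(Y)] The finite part $\pi_f$ is that of a generic endoscopic
representation. The lower constituent has weight two and level dividing $N$.
Again, it contributes in degree three only.
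\item[(P)] The representation is a Saito--Kurokawa lift of a newform $f$ of
weight four, trivial character and level dividing $N$. Its finite part is
determined by $f$. It contributes either in Hodge types $(3,0)$ and $(0,3)$,
with multiplicity one, or in Hodge types $(1,1)$ and $(2,2)$.
\item[(F)] The representation is trivial. It contributes in Hodge types
$(p,p)$.
\end{enumerate}
In particular, the packets of Soudry and of Howe--Piatetski-Shapiro type do not
occur.

\begin{Prop}\label{Dec}
Over $\Qb$, the motive of $\overline M_N$ is a direct sum of powers of $\LL$,
of motives $\CW(\pi_f)$ of types {\rm(G)} and {\rm(Y)}, and of motives
$\mathcal S(f)$ of type {\rm(P)}. Each $\mathcal S(f)$ is defined over $\Q$,
and depends only on $f$. It is self-dual up to a Tate twist. Its realization is
the two-dimensional Galois representation of $f$.
\end{Prop}

\begin{proof}
Arithmetic subgroups of $Sp_4(\Q)$ have finite Abelianization. So $H^1$ and
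$H^5$ of $\overline M_N$ vanish. Holomorphic $2$-forms on $\overline M_N$
inject into the part of weight two of $H^2(M_N)$, which is a quotient of
intersection cohomology. By the above list, there are none. The Lefschetz
theorems show that $H^2$ and $H^4$ are spanned by algebraic classes. Thus the
even cohomology splits off as a sum of powers of $\LL$ over $\Qb$. The
complement is a motive $h^3$ over $\Q$, self-dual up to a Tate twist, and
realizing to $H^3(\overline M_N)$.

The kernel of $H^3(\overline M_N)\to H^3(M_N)$ comes from $H^1$ of resolutions
of the boundary divisors. The divisors above the zero-dimensional cusps are
quotients of toric surfaces. As $N$ is squarefree, every one-dimensional cusp
is the modular curve of level one \cite{PY}. The divisor above it is fibred
over that curve, in quotients of elliptic curves by $\pm1$. So all boundary
divisors are unirational, and the kernel is zero. By duality, $H^3_c(M_N)$
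surjects onto $H^3(\overline M_N)$. Hence $H^3(\overline M_N)$ equals interior
cohomology.

Interior cohomology contains cuspidal cohomology, and is a subquotient of
intersection cohomology. In degree three, all representations in the list are
discrete series at infinity, hence cuspidal. So the three spaces agree.

The closures of Hecke correspondences therefore induce the usual Hecke
operators on the realizations of the $h^3$. This also holds for correspondences
between two different levels. We get a decomposition of $h^3$ into motives
$\CW'(\pi_f)$, cut out by primitive idempotents. By the irreducibility of
$\pi_f$ and Lemma~\ref{Transport}~(b), the motive $\CW'(\pi_f)$ does not depend
on $N$. It is self-dual up to a Tate twist, because $\pi_f\cong\pi_f^\vee$.

For types (G) and (Y), lift the restriction morphism from the Chow motive of
$\overline M_N$ to $C(\Q)$ to a morphism with target $I(\Q)$, using
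Theorem~\ref{Int}~(a). By Lemma~\ref{NonEis}, this yields a morphism
$\CW'(\pi_f)\to\CW(\pi_f)$ with bijective realization. Duality yields one in
the opposite direction. So the two motives are isomorphic.

For type (P), put $\mathcal S(f):=\CW'(\pi_f)$. Let $Q_p(T)$ be the Hecke
polynomial of $f$ at a good prime $p$. By the congruence relation
\cite[Chap.~VII]{FC}, Frobenius on $\mathcal S(f)_\ell$ is killed by
$Q_p(T)(T-p)(T-p^2)$. As $\mathcal S(f)_\ell$ is pure of weight three,
Frobenius is already killed by $Q_p(T)$. The theorem of Chebotarev and
\cite{BLR} show that $\mathcal S(f)_\ell$ is a direct sum of copies of the
representation of $f$. It has dimension two.
\end{proof}

\begin{Prop}\label{Large}
Let $\pi_f$ be of type {\rm(G)}, and let $\ell\ge5$ be prime to $N$. Then
$\CW(\pi_f)_\ell$ is large.
\end{Prop}

\begin{proof}
Let $\rho$ be the semi-simplification of $\CW(\pi_f)_\ell$. It is symplectic by
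Poincar\'e duality. It is pure of weight three, and crystalline at $\ell$, with
four distinct Hodge--Tate weights. For $p\ne\ell$, local-global compatibility
\cite[Sect.~3]{Mok} identifies its Frobenius semi-simple Weil--Deligne
representation with the parameter of $\pi_p$, up to an unramified twist. This
parameter has trivial determinant, and conductor exponent at most one. So
inertia at $p$ acts trivially if $\pi_p$ is unramified, and through a
non-trivial group of transvections otherwise.

Geometric characters of $\Gal(\Qb/\Q)$ have even weight. So if $\rho$ is
reducible, it is a sum of two irreducible representations of dimension two. The
determinant of each is unramified outside $\ell$, crystalline at $\ell$, and of
weight six. It is therefore the inverse cube of the cyclotomic character, and
hence odd. For $\ell\ge5$, an odd irreducible geometric representation of
dimension two with distinct Hodge--Tate weights is modular up to twist. (This
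case of the Fontaine--Mazur conjecture was completed in \cite{Pan}.) By
\cite{JS}, this contradicts the cuspidality of $\Pi$. So $\rho$ is irreducible,
and equals $\CW(\pi_f)_\ell$.

Let $\mathcal G$ be the Zariski closure of the image of $\rho$. Its component
group defines a finite extension of $\Q$. This extension is unramified at
$p\ne\ell$, where inertia is unipotent. It is unramified at $\ell$, because a
crystalline representation with finite image is unramified. Thus $\mathcal G$
is connected.

The derived group of $\mathcal G$ is then a connected semi-simple subgroup of
$Sp_4$ acting irreducibly. It is either $Sp_4$, or the image of $SL_2$ under
$\Sym^3$. In the second case, $\mathcal G$ contains no transvection, so $\pi_f$
is everywhere unramified. It then gives rise to a Siegel cusp form of weight
three and level one. There is no such form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Para}]
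By Proposition~\ref{Dec} and Theorem~\ref{Main}~(a), the motive of $X$ is, over
$\Qb$, a direct sum of Tate twists of tensor products of motives of three
kinds:
\begin{enumerate}
\item[(1)] $\CM(\sigma_f)$, for $\sigma$ of weight two, trivial character and
squarefree level,
\item[(2)] $\mathcal S(f)$, for $f$ of weight four, trivial character and
squarefree level,
\item[(3)] $\CW(\pi_f)$, for $\pi_f$ of type (G).
\end{enumerate}
We check the hypotheses of Proposition~\ref{Crit} for them.

Twisting a newform of trivial character and squarefree level by a character
ramified at $p$ makes its level divisible by $p^2$. Hence the forms in (1) and
(2) are not of CM type, and distinct ones are not twists of each other. In
particular, condition (i) follows from \cite{R} and from
Proposition~\ref{Large}. Condition (ii) follows from Propositions~\ref{Formal}
and \ref{Dec}.

As for (iii), the realizations in (1) and (2) cannot be twists of each other,
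since their Hodge--Tate weights differ by one and by three, respectively.
Within each of the kinds (1) and (2), the motive depends only on the newform.
For kind (3), condition (iii) was checked in the proof of
Theorem~\ref{Main}~(b).

Thus every class fixed by an open subgroup of $\Gal(\Qb/\Q)$ is a
$\Qb_\ell$-linear combination of classes of cycles over $\Qb$. Averaging brings
the cycles down to $k$. The statement with coefficients in $\Q_\ell$ follows by
linear algebra.
\end{proof}

For two factors, the analytic form of the conjecture holds as well.

\begin{Cor}
Let $N$ and $N'$ be squarefree, and put $X=\overline M_N\times\overline M_{N'}$.
Let $S$ be a sufficiently large finite set of primes. For every $n$, the order
of the pole of $L^S(H^{2n}(X),s)$ at $s=n+1$ equals the rank of the group of
cycles of codimension $n$ on $X$, defined over $\Q$, modulo homological
equivalence.
\end{Cor}

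\begin{proof}
By Theorem~\ref{Para}, the rank is the dimension of the space of Galois
invariants in $H^{2n}(X)(n)$. By Proposition~\ref{Dec}, this representation is
a direct sum of Artin representations and of representations
$(W\otimes W')(3)$. Here $W$ and $W'$ are irreducible, and are attached to
unitary cuspidal representations $\Pi$ and $\Pi'$ of $GL_2$ or $GL_4$.

For Artin representations, the order of the pole equals the dimension of the
invariants. The function $L^S(s,\Pi\times\Pi')$ has a simple pole at $s=1$ if
$\Pi'\cong\Pi^\vee$, and is regular and non-zero there otherwise \cite{JS,Sh}.
By Schur's lemma, this is again the dimension of the invariants.
\end{proof}

\end{document}
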